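\documentclass[reqno]{amsart}
\usepackage{amssymb,natbib}
\renewcommand{\cite}{\citet}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\hU}{\widehat U}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\TW}{F_{\mathrm{TW}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\weak}[1]{\xrightarrow[#1]{\mathrm{(d)}}}

\begin{document}

\title[The East process and the Tracy-Widom distribution]
{Tracy-Widom fluctuations and cutoff for the two-dimensional East
process near an axis}
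\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the East process on the 2-dimensional integer lattice: a vertex
whose left or lower neighbour is active is refreshed at rate one, becoming
active with probability $q$. Let $\tau(n,m)$ be the time at which activity
started at the origin reaches $(n,m)$. We show that, for every $0<q<1$ and
$0<a<3/14$, a centered and rescaled version of $\tau(n,[n^a])$ converges weakly
to the Tracy-Widom distribution. The process is not attractive, and the proof
uses no monotonicity. We also find, to leading order in $\theta$, the gain in
speed in the direction $(1,\theta)$, and we prove cutoff, at every $q$, on all
rectangles whose aspect ratio is below a positive constant.
\end{abstract}

\maketitle

\section{Introduction}
Kinetically constrained models are reversible spin systems used in physics to
describe the slow dynamics of glass-forming liquids (\citealp{HT25}). The best
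understood of them is the East process (\citealp{JE91}). Each site of $\Z$ is
\emph{active} or \emph{inactive} (one also says vacant or occupied) and carries a
Poisson clock of rate one. A ring is \emph{legal} if the left neighbour of the
site is active. At a legal ring a coin is tossed, which makes the site active
with probability $q$, $0<q<1$, and inactive otherwise. \cite{B13} showed that the
rightmost active site, called the \emph{front}, has a speed $v>0$.
\cite{GLM15} proved a central limit theorem for the front, and deduced that the
chain on $n$ sites has cutoff at time $n/v$.

On $\Z\times\Z$, a ring at $z$ is legal if $z-(1,0)$ or $z-(0,1)$ is active.
Start with the origin as the only active vertex, and let $\tau(n,m)$ be the first
time at which $(n,m)$ is active. Here much less is known. An additional active
vertex may help to erase its neighbour, so the process is not attractive,
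subadditivity is unavailable, and even a shape theorem is missing. \cite{CFM15}
showed that the mixing time of a box is of the order of its side. \cite{CM22}
estimated the speed of growth as $q\to0$ and proved cutoff on boxes for small $q$.
\cite{CM25} treated cutoff for $q$ near $1$, by a method which depends on the
value of the critical probability of oriented percolation. Like other planar
growth processes, the model should belong to the Kardar-Parisi-Zhang class. As
far as we know, however, no limit law for $\tau$ has been obtained off the axes,
for any $q$. Our aim is to obtain one, for all $q$.

The limit comes from \emph{Brownian directed percolation}. For independent
standard Brownian motions $B^{(0)},B^{(1)},\ldots$, put
\[
Z_{t,m}:=\sup_{0=t_{-1}\le t_0\le\cdots\le t_m=t}\
\sum_{j=0}^m\big[B^{(j)}_{t_j}-B^{(j)}_{t_{j-1}}\big].
\]
Let $\lambda_m$ be the largest eigenvalue of a GUE matrix of dimension $m$. By
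\cite{Bar01} and \cite{GTW01}, and by \cite{TW94}, respectively,
\begin{equation}\label{gue}
Z_{t,m}\stackrel{\mathrm{(d)}}{=}\sqrt t\,\lambda_{m+1},
\qquad m^{1/6}(\lambda_m-2\sqrt m)\weak{m\to\infty}\TW .
\end{equation}
To see why $Z$ is relevant, look at the front of the horizontal line $j$. While
it is far ahead of the lower lines, it moves as a one-dimensional front, that
is, roughly as $vt+\sigma B^{(j)}_t$ for some $\sigma>0$. When it falls behind
them, it is restarted from below. If this interaction amounts to a reflection,
then the front of line $m$ should be near $vt+\sigma Z_{t,m}$.

Approximations by $Z$ give Tracy-Widom limits for last passage percolation in
thin rectangles (\citealp{BM05,BS05}) and for one-sided ballistic deposition
(\citealp{GRSZ25}). Our plan is taken from \cite{KT13}, who studied longest paths
in a directed random graph. They enclose the longest path between two maxima,
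over dissections of an interval, of partial sums attached to the lines. The
bounds lose little at each change of line, and the partial sums, which are
provided by skeleton points, are then coupled with Brownian motions.

All these models are defined by optimal paths, and the East process is not. A
line can be held back by the line below it, so even the reflection has to be
proved. We replace skeleton points by a martingale attached to the front, using
the Poisson equation as in \cite{G69}. We then give line $j$ a handicap
proportional to $j$. The line which leads in spite of the handicaps is far ahead
of all lower lines, and so moves freely. The main step is to show that, unless
the top line leads, the lead changes hands quickly, and that the gain made at
these changes pays for the time during which the top line is not free.

The resulting estimates do not depend on how many lines lie below, or on the
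initial configuration. In the last section we use this to treat directions of
small fixed slope, and mixing on rectangles. We do not prove a shape theorem,
a limit law at fixed slope, or cutoff on squares.

\section{The one-dimensional East process}
Write $1$ for active and $0$ for inactive. Let $\Omega$ be the set of
$\eta\in\{0,1\}^\Z$ having a front $F(\eta)$, and let $\eta^x$ be $\eta$ flipped
at $x$. The process has semigroup $P_t$ and generator
\[
\cL f(\eta)=\sum_x r_x(\eta)[f(\eta^x)-f(\eta)],\qquad
r_x(\eta)=\eta(x-1)\big[q(1-\eta(x))+(1-q)\eta(x)\big].
\]
The front makes unit steps, and $\cL F=q-(1-q)\eta(F-1)$. We use two known facts.
\begin{itemize}
\item[(E1)] (\citealp{AD02}) The spectral gap of the chain on $\{1,\dots,\ell\}$,
with site $0$ kept active, is at least some $\gamma>0$ not depending on $\ell$.
\item[(E2)] (\citealp{B13}; \citealp[Thm.\ 3.1]{GLM15}) There are a probability
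measure $\nu$ and constants $\alpha,v^*>0$ such that, uniformly in the initial
configuration in $\Omega$, the law at time $t$ of the $[v^*t]$ sites behind the
front is within $O(e^{-t^\alpha})$ of the corresponding marginal of $\nu$, in
total variation. The speed $v=\nu(\cL F)$ is positive.
\end{itemize}
Let $\osc_\ell(f)$ be the supremum of $|f(\eta)-f(\eta')|$ over pairs which have
the same front $F$ and agree on $[F-\ell,F]$. Call $f:\Omega\to\R$
\emph{quasi-local} if it is bounded, translation invariant, and
$\osc_\ell(f)=O(\ell^{-A})$ for every $A$. We write $\|f\|$ for the supremum
norm.

\begin{lemma}\label{corrector}
There are quasi-local functions $g,h$ and constants $\sigma,\gamma_0>0$ such
that $\Psi:=F+g$ satisfies
\[
\cL\Psi=v,\qquad
\Gamma:=\sum_x r_x(\eta)[\Psi(\eta^x)-\Psi(\eta)]^2\ge\gamma_0,\qquad
\cL h=\sigma^2-\Gamma .
\]
Consequently $\xi:=\Psi(\eta_t)-\Psi(\eta_0)-vt$ satisfies, for every $\eta_0$,
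\begin{equation}\label{twomoments}
\E\xi=0,\qquad \E[\xi^2+h(\eta_t)-h(\eta_0)]=\sigma^2t .
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be quasi-local with $\nu(f)=0$. By (E2),
$\|P_tf\|\le2\osc_{v^*t}(f)+O(e^{-t^\alpha})=O(t^{-A})$ for every $A$, so
$u:=\int_0^\infty P_tf\,dt$ is bounded. Run two configurations which agree on
$[F-\ell,\infty)$ with the same clocks and coins. Disagreements advance, and the
front recedes, no faster than Poisson processes of rate one. Hence, for
$t\le\ell/8$,
$\osc_\ell(P_tf)\le\osc_{\ell/2}(f)+Ce^{-c\ell}$. Splitting the integral at
$\ell/8$ shows that $u$ is quasi-local. In particular the series defining $\cL u$
converges uniformly and Dynkin's formula applies. Since
$P_tu-u=-\int_0^tP_sf\,ds$, we get $\cL u=-f$.

The choice $f=\cL F-v$ gives $g$. Then $\Gamma$ is quasi-local, and the choice
$f=\Gamma-\sigma^2$, with $\sigma^2:=\nu(\Gamma)$, gives $h$. For a large fixed
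$\ell$, the sites $x<F-\ell$ contribute at most $v/2$ to the sum $\cL\Psi=v$. The
other sites have total rate at most $\ell+2$, so the Cauchy-Schwarz inequality
gives $\Gamma\ge v^2/(4\ell+8)$. In particular $\sigma>0$. Finally,
$\Psi(\eta_t)-vt$ is a martingale with bracket $\int_0^t\Gamma(\eta_s)\,ds$,
which gives \eqref{twomoments}.
\end{proof}

Since $g$ is bounded, $\sigma^2=\lim_t t^{-1}\operatorname{var}F(\eta_t)$ is the
diffusion constant of the front.

\section{Statement of the main results}
Call a configuration on $\Z\times\Z$ \emph{admissible} if its active vertices
form a finite subset of the quadrant $\Z_+^2$ containing the origin. The dynamics
preserves this property, and the origin stays active forever. (In some of the
papers quoted above the origin is left unconstrained instead.) For $z\ne0$, let
$\tau(z)$ be the time of the first legal ring at $z$ whose coin says ``active''.
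If $z$ is initially inactive, this is the time used in the introduction. In the
first two theorems only the origin is initially active.

\begin{theorem}\label{main}
For all $0<q<1$ and $0<a<3/14$,
\[
n^{a/6}\bigg(\frac{n/v-\tau(n,[n^a])}{\sigma v^{-3/2}\sqrt n}-2\sqrt{n^a}\bigg)
\weak{n\to\infty}\TW .
\]
\end{theorem}

\begin{theorem}\label{slope}
Let $0<q<1$ and $\eps>0$. For all sufficiently small $\theta>0$, almost surely,
\[
\limsup_{n\to\infty}\bigg|\frac{\tau(n,[\theta n])}{n}
-\Big(\frac1v-2\sigma v^{-3/2}\sqrt\theta\Big)\bigg|\le\eps\sqrt\theta .
\]
\end{theorem}

Thus, at every $q$, the growth is strictly faster just off the axis than on it.
The square root is the analogue of the law found by \cite{M04} for last passage
percolation.

The restriction of the process to $\{0,\dots,n\}\times\{0,\dots,m\}$, with the
origin active, is a Markov chain. It is reversible for the product measure $\pi$
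under which the other vertices are active with probability $q$. Let
$\mathrm{dist}_{n,m}(t)$ be its total variation distance from $\pi$ at time $t$,
maximized over initial states, and let $\Phi$ be the standard normal distribution
function.

\begin{theorem}\label{cutoff}
For every $0<q<1$ there is $\theta_0>0$ such that, if $m=m(n)\le\theta_0n$, then
\[
\mathrm{dist}_{n,m}\big(n/v+s\,\sigma v^{-3/2}\sqrt n\big)
\xrightarrow[n\to\infty]{}1-\Phi(s),\qquad s\in\R .
\]
\end{theorem}

In Section \ref{bounds} we attach a martingale to each line and bound the front
of a strip, from both sides, by maxima over dissections. In Section \ref{brown}
the martingales are coupled with Brownian motions, and Theorem \ref{main}
follows. The other two theorems are proved in Section \ref{fixed}. The passage
from a strip to a single vertex rests on an estimate given in the appendix.

\section{Leading lines and pathwise bounds}\label{bounds}
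The initial configuration is admissible throughout. Line $j$ is
$\Z\times\{j\}$, and its configuration at time $t$ is $\eta^{(j)}_t$. We write
$F^{(j)}_t$ and $\Psi^{(j)}_t$ for the values of $F$ and $\Psi$ on it; both are
$-\infty$ if the line has no active vertex. A line is not influenced by the lines
above it. The front of the strip of lines $0,\dots,j$ is
\[
U^{(j)}_t:=\max_{0\le i\le j}F^{(i)}_t,\qquad U^{(-1)}_t:=-\infty .
\]
Although $F^{(j)}$ can make long jumps,
\begin{equation}\label{unit}
U^{(j)}\text{ makes unit steps, and decreases at rate at most one.}
\end{equation}
Indeed, a new active vertex has an active neighbour to its left or below it. A
decrease requires erasing the only active vertex of the last occupied column of
the strip, and this needs its left neighbour to be active.

Fix $0<\delta<1/100$, let $T$ be a large integer, and put
\[
\kappa:=T^\delta,\qquad d:=\max(1,2\|h\|/\sigma^2).
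\]
An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $A$,
it fails with probability at most $C_AT^{-A}$. Constants may depend on $q$ and
$\delta$, but never on the initial configuration or on the line considered. We
often use Burkholder's inequality in the following form: for $p\ge2$, a
martingale with $u$ increments, each of bounded $p$th moment, has a maximum of
$L^p$ norm $O(\sqrt u)$.

The \emph{cell} $(j,k)$ is line $j$ during the time interval $[kd,(k+1)d]$. Give
each cell an independent fair sign $\chi_{j,k}$. Let $\cF_k$ be generated by the
clocks, coins and signs of all cells $(i,r)$ with $r<k$. Let
$\cG_{j,k}\supset\cF_k$ be generated by those of all cells except $(j,r)$,
$r\ge k$. Thus $\cG_{j,k}$ contains the whole future of the lines below $j$. Put
\[
\hU_{j,k}:=\max\{U^{(j)}_t:\ kd\le t\le(k+1)d\}.
\]
Let $\ell^+(x)$ be the largest $\ell$ such that the sites $x+1,\dots,x+\ell$ ring
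in this order within the cell $(j,k)$. Define $\ell^-(x)$ likewise with the sites
$x,x-1,\dots,x-\ell+1$. Omitting terms whose argument is $-\infty$, set
\[
\zeta_{j,k}:=\max\big\{\ell^+(\hU_{j-1,k}),\ \ell^+(F^{(j)}_{kd}),\
\ell^-(F^{(j)}_{kd})\big\}.
\]
Given $\cG_{j,k}$, each term is Poisson with mean $d$. To the right of
$\hU_{j-1,k}$, activity on line $j$ can only pass from a site to the next one.
Hence
\begin{equation}\label{speed}
\E[e^{\zeta_{j,k}}\mid\cG_{j,k}]\le C,\qquad
\hU_{j,k}\le\max(F^{(j)}_{kd},\hU_{j-1,k})+\zeta_{j,k}.
\end{equation}

If $F^{(j)}_{kd}>-\infty$, the \emph{free copy} of the cell is the one-dimensional
process started from $\eta^{(j)}_{kd}$ and driven by the clocks and coins of the
cell. Let $\tilde\eta$ be its final state, and
$\xi_{j,k}:=\Psi(\tilde\eta)-\Psi^{(j)}_{kd}-vd$. The front of the free copy
stays within $\zeta_{j,k}$ of its starting point.

\begin{definition}[Clean cells]
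The cell $(j,k)$ is \emph{clean} if $F^{(j)}_{kd}\ge\hU_{j-1,k}+\kappa/2$.
\end{definition}

This is a $\cG_{j,k}$-measurable property, and all cells of line $0$ have it. In
any cell, line $j$ and its free copy agree to the right of
$\hU_{j-1,k}+\zeta_{j,k}$. So, if the cell is clean and $\zeta_{j,k}\le\kappa/8$,
they have the same front throughout the cell and agree on $\kappa/5$ sites behind
it. In that case
\begin{equation}\label{free}
|\Psi^{(j)}_{(k+1)d}-\Psi^{(j)}_{kd}-vd-\xi_{j,k}|\le\osc_{\kappa/5}(g)\le1/T .
\end{equation}
Together with \eqref{speed}, this shows that in every clean cell
\begin{equation}\label{freeup}
\begin{gathered}
\Psi^{(j)}_{(k+1)d}-\Psi^{(j)}_{kd}-vd\le\xi_{j,k}+e_{j,k},\\
e_{j,k}:=1/T+(2\zeta_{j,k}+4\|g\|)\1(\zeta_{j,k}>\kappa/8).
\end{gathered}
\end{equation}

We can now define the partial sums. Let $h_{j,k}:=h(\eta^{(j)}_{kd})$, with the
value $0$ if the line has no active vertex, and put
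\[
X_{j,k}:=\begin{cases}\xi_{j,k},&\text{if $(j,k)$ is clean},\\
\chi_{j,k}\sqrt{\sigma^2d+h_{j,k}-h_{j,k+1}},&\text{otherwise},\end{cases}
\qquad S^{(j)}_k:=\sum_{r<k}X_{j,r}.
\]
The second alternative is chosen so that the variance accumulates at the correct
rate however often the line is disturbed. Indeed, for every $p$,
\begin{equation}\label{mart}
\begin{gathered}
\E[X_{j,k}\mid\cG_{j,k}]=0,\qquad \E[|X_{j,k}|^p\mid\cG_{j,k}]\le C_p,\\
\E[X_{j,k}^2+h_{j,k+1}-h_{j,k}\mid\cG_{j,k}]=\sigma^2d+O(1/T).
\end{gathered}
\end{equation}
For a cell which is not clean this is immediate. For a clean one it follows from
\eqref{twomoments}, since $|h(\tilde\eta)-h_{j,k+1}|\le\osc_{\kappa/5}(h)$ unless
$\zeta_{j,k}>\kappa/8$.

Let $\mathcal T_{K,m}$ be the set of integer dissections
$0=k_{-1}\le k_0\le\cdots\le k_m=K$, and let
\[
\varrho^{(j)}(k',k):=\kappa+\max_{k'\le r\le k}(2\zeta_{j,r}+|X_{j,r}|)
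+\sum_{r=k'}^ke_{j,r}.
\]

\begin{lemma}\label{upper}\emph{(Upper bound)}
If only the origin is initially active, then, for all $m,K\ge0$,
\[
\hU_{m,K}-vKd\le\max_{\mathcal T_{K,m}}\sum_{j=0}^m
\big[S^{(j)}_{k_j}-S^{(j)}_{k_{j-1}}+\varrho^{(j)}(k_{j-1},k_j)\big].
\]
\end{lemma}

\begin{proof}
Summing \eqref{freeup} along line $0$ and using \eqref{speed} gives the case
$m=0$. It remains to find, for $j\ge1$ and $k\ge0$, some $k'\le k$ with
\[
\hU_{j,k}-vkd\le\hU_{j-1,k'}-vk'd+S^{(j)}_k-S^{(j)}_{k'}+\varrho^{(j)}(k',k).
\]
The cell $(j,0)$ is not clean. Let $k'\le k$ be the largest index for which
$(j,k')$ is not clean. By \eqref{speed},
$\hU_{j,k'}\le\hU_{j-1,k'}+\kappa/2+\zeta_{j,k'}$, which suffices if $k'=k$.
Otherwise we have $F^{(j)}_{(k'+1)d}\le\hU_{j,k'}$ and
$\hU_{j,k}\le F^{(j)}_{kd}+\zeta_{j,k}$. Summing \eqref{freeup} over the clean
cells $k'<r<k$, and using $2\|g\|\le\kappa/2$, gives the claim.
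\end{proof}

For the lower bound we introduce the handicaps:
\[
Y_{i,k}:=\Psi^{(i)}_{kd}-i\kappa-vkd,\qquad V_{j,k}:=\max_{0\le i\le j}Y_{i,k}.
\]
Note that $V_{j,k}$ is finite, is nondecreasing in $j$, and satisfies
\begin{equation}\label{UV}
U^{(j)}_{kd}-j\kappa-\|g\|\le V_{j,k}+vkd\le U^{(j)}_{kd}+\|g\| .
\end{equation}

\begin{definition}[Leading lines]
Line $i$ \emph{leads} at step $k$ if $Y_{i,k}>V_{i,k}-1$.
\end{definition}

\begin{lemma}\label{lead}
Suppose that line $i$ leads at step $k$. Then, given $\cF_k$, w.o.p.,
\[
\hU_{i-1,k}\le F^{(i)}_{kd}-3\kappa/4,\qquad
\zeta_{i,k}\le\kappa/8,\qquad\zeta_{i+1,k}\le\kappa/8 .
\]
In particular, the cell $(i,k)$ is then clean and \eqref{free} holds for it.
\end{lemma}

\begin{proof}
For $i'<i$ we have $F^{(i')}_{kd}\le F^{(i)}_{kd}-(i-i')\kappa+1+2\|g\|$.
Iterating \eqref{speed},
\[
\hU_{i-1,k}\le\max_{i'<i}\Big[F^{(i')}_{kd}+\sum_{r=i'}^{i-1}\zeta_{r,k}\Big].
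\]
By successive conditioning, the last sum exceeds $(i-i')\kappa/8$ with
probability at most $(Ce^{-\kappa/8})^{i-i'}$. The sum of these bounds over $i'$
is $O(e^{-\kappa/8})$, uniformly in $i$. The remaining two statements follow
from \eqref{speed}.
\end{proof}

The next lemma says that a line cannot be trapped by the line below it.

\begin{lemma}\label{escape}
Suppose that line $i$ has an active vertex at time $0$. Let $\beta$ be the first
time at which $F^{(i)}-U^{(i-1)}\le\kappa/2$ or $F^{(i+1)}-F^{(i)}\ge2\kappa$.
Then $\P(\beta\le\kappa^5)\ge c\kappa^{-2}$.
\end{lemma}

\begin{proof}
Put $G:=F^{(i+1)}-F^{(i)}$ and $D:=\Psi^{(i+1)}-\Psi^{(i)}$, so that
$|D-G|\le2\|g\|$. Let $\phi(\ell):=\sum_{r\ge\ell-1}\osc_r(g)$, which decays
faster than any power of $\ell$.

Consider a time before $\beta$ at which $G\ge1$. The flips of line $i+1$ which
are not allowed by the one-dimensional rule occur at distance at least $G$ behind
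its front, at rate at most one per site. By Lemma \ref{corrector}, the drift of
$\Psi^{(i+1)}$ is therefore within $\phi(G)$ of $v$. Similarly, the drift of
$\Psi^{(i)}$ is within $\phi(\kappa/2)$ of $v$. Both fronts make unit steps, and
the two lines never flip simultaneously. Hence the drift of $D^2$ is at least
\[
\gamma_0-2(G+2\|g\|)\big(\phi(G)+\phi(\kappa/2)\big).
\]
There is a constant integer $G_0\ge1$ such that, for large $T$, this is at least
$\gamma_0/2$ whenever $G_0\le G\le2\kappa$. Let $G_1:=G_0+\lceil4\|g\|\rceil+1$.

Let $x:=F^{(i)}_0$, and consider the following event in the time interval
$[0,1]$. The vertices $(x,i)$ and $(x+1,i)$ do not ring, while
$(x,i+1),\dots,(x+G_1,i+1)$ ring exactly once each, in this order, with coins
saying ``active''. Its probability is a positive constant, and on it either
$\beta\le1$ or $G_1\le G<2\kappa$ at time $1$.

In the second case, let $\beta'$ be the minimum of $\beta$ and the first time
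after $1$ at which $G=G_0$. Up to time $\beta'$ we have $|D|\le3\kappa$, and
$D_t^2-\gamma_0t/2$ is a submartingale. Moreover $D_1^2\ge(G_0+2\|g\|)^2+1$,
whereas $D_{\beta'}^2\le(G_0+2\|g\|)^2$ if $\beta'<\beta$. Optional stopping,
conditionally on the state at time $1$, gives
\[
\E(\beta'-1)\le18\kappa^2/\gamma_0,\qquad\P(\beta'=\beta)\ge1/(9\kappa^2).
\]
By Markov's inequality $\P(\beta'>\kappa^5)\le C\kappa^{-3}$, and the lemma
follows.
\end{proof}

\begin{lemma}\label{lower}\emph{(Lower bound)}
For each $j\ge0$, w.o.p.,
\[
V_{j,l}-V_{j,k}\ge S^{(j)}_l-S^{(j)}_k-\kappa^{10}
\qquad\text{for all }0\le k\le l\le T .
\]
Consequently, for each $m\le T^2$, w.o.p., for all $K\le T$,
\[
V_{m,K}\ge V_{0,0}+\max_{\mathcal T_{K,m}}\sum_{j=0}^m
\big[S^{(j)}_{k_j}-S^{(j)}_{k_{j-1}}\big]-(m+1)\kappa^{10}.
\]
\end{lemma}

\begin{proof}
We follow a reference line $I_k\le j$. Let $I_0$ be the largest maximizer of
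$Y_{i,0}$ over $i\le j$. If $Y_{I_k,k+1}>V_{j,k+1}-1$, put $I_{k+1}:=I_k$.
Otherwise let $I_{k+1}$ be the largest maximizer of $Y_{i,k+1}$ over $i\le j$,
and say that there is a \emph{change} at step $k+1$. Then
$Y_{I_k,k}>V_{j,k}-1$, so line $I_k$ leads at step $k$. Let $N(k,l)$ be the
number of changes in $(k,l]$. Each change gains at least $1$. By Lemma
\ref{lead}, w.o.p., for all $k\le l\le T$,
\begin{equation}\label{gain}
V_{j,l}-V_{j,k}\ge Y_{I_l,l}-Y_{I_k,k}-1
\ge\sum_{r=k}^{l-1}\xi_{I_r,r}+N(k,l)-2 .
\end{equation}

We next bound $u(k,l):=\#\{r\in[k,l):I_r<j\}$. Suppose that $I_k=i<j$, and that
there is no change at steps $k+1,\dots,k+\lceil\kappa^5\rceil$. At each step $r$
of this stretch, line $i$ leads and $Y_{i+1,r}<Y_{i,r}+1$, so that
$F^{(i+1)}_{rd}-F^{(i)}_{rd}\le\kappa+C$. Outside an event of probability
$O(T^{-1})$, Lemma \ref{lead} and \eqref{speed} then give
\[
F^{(i)}-U^{(i-1)}\ge5\kappa/8,\qquad F^{(i+1)}-F^{(i)}\le5\kappa/4+C
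\]
throughout $[kd,kd+\kappa^5]$. By Lemma \ref{escape}, these inequalities fail
with probability at least $c\kappa^{-2}$. Hence, given $\cF_k$, a change occurs
within $\lceil\kappa^5\rceil$ steps with probability at least $c\kappa^{-2}/2$.
By repetition, the probability of no change in $\kappa^8$ steps is at most
$e^{-c'\kappa}$. Therefore, w.o.p., for all $k\le l\le T$,
\begin{equation}\label{stuck}
u(k,l)\le2\kappa^8(N(k,l)+1).
\end{equation}

Finally we compare $\xi_{I_r,r}$ with $X_{j,r}$. By Lemma \ref{lead}, w.o.p.\
they are equal for all $r<T$ with $I_r=j$. Since $\cF_r\subset\cG_{i,r}$ for
every $i$, the variables
\[
W_r:=\1(I_r<j)(\xi_{I_r,r}-X_{j,r})
\]
are martingale differences for $(\cF_r)$, with bounded conditional moments. For
each $k,u\le T$, apply Burkholder's inequality to the first $u$ terms after step
$k$ for which $I_r<j$. A union bound and \eqref{stuck} show that, w.o.p., for all
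$k\le l\le T$,
\[
\Big|\sum_{r=k}^{l-1}W_r\Big|\le\kappa\sqrt{u(k,l)}\le N(k,l)+1+\kappa^{10}/2 .
\]
When this is inserted in \eqref{gain}, the term $N(k,l)$ cancels and the first
statement follows. The second follows from the first, because
$V_{j,k}\ge V_{j-1,k}$.
\end{proof}

\section{Comparison with Brownian directed percolation}\label{brown}
\subsection{Coupling with Brownian motions}
We use the Skorokhod-Strassen embedding (\citealp[Thm.\ A.1]{HH80}). A square
integrable martingale started at $0$, with differences $X_k$, can be realized as
a Brownian motion sampled at increasing stopping times. Given the past, the $k$th
time increment has the same mean as $X_k^2$, and its $p$th moment is at most
$C_p$ times that of $X_k^2$.

The \emph{block} $(j,b)$ consists of the cells $(j,k)$ with $bT\le k<(b+1)T$. We
order the blocks lexicographically. Given Brownian motions $B^{(j)}$, put
\begin{align*}
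R_{j,b}&:=\max\big|S^{(j)}_k-S^{(j)}_{bT}-\sigma(B^{(j)}_t-B^{(j)}_{bTd})\big|,\\
\Delta_{j,b}&:=2R_{j,b}+\varrho^{(j)}(bT,(b+1)T-1),
\end{align*}
where the maximum is over $k$ and $t$ with $kd,t\in[bTd,(b+1)Td]$ and
$|t-kd|\le d$.

\begin{lemma}\label{embed}
On an enlarged probability space there are independent standard Brownian motions
$B^{(j)}$ with the following property. For every $p$, conditionally on the
clocks, coins, signs and Brownian increments of all earlier blocks, the $L^p$
norm of $\Delta_{j,b}$ is at most $C_pT^{1/4+\delta}$.
\end{lemma}

\begin{proof}
Condition on the earlier blocks. The $L^p$ norm of the term $\varrho^{(j)}$ is
$O(\kappa)$, by \eqref{speed} and \eqref{mart}. By \eqref{mart}, the $X_{j,k}$ in
the block are martingale differences with bounded moments. We relabel them
$X_0,\dots,X_{T-1}$. Again by \eqref{mart}, $\sum_{r<k}X_r^2-\sigma^2dk$ differs
by $O(1)$, for $k\le T$, from a martingale whose increments have bounded moments.

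Embed $\sum_{r<k}X_r$ in a Brownian motion $B$ at times $s_k$. Then
$s_k-\sum_{r<k}X_r^2$ is another such martingale. Hence, w.o.p.,
\[
\max_{k\le T}|s_k-\sigma^2dk|\le T^{1/2+\delta}.
\]
On this block we give $B^{(j)}$ the increments of $\sigma^{-1}B_{\sigma^2t}$.
Gaussian tail bounds for the oscillations of $B$ show that
$R_{j,b}\le T^{1/4+\delta}$ w.o.p. All $L^p$ norms of $R_{j,b}$ are $O(\sqrt T)$,
so the Cauchy-Schwarz inequality takes care of the exceptional event.

To place $B$ on the space of the East process, sample it from its conditional law
given $X_0,\dots,X_{T-1}$ and the earlier blocks, using a fresh uniform variable.
The clocks, coins and signs of later blocks remain independent of all that has
been constructed. Given the earlier blocks, $B$ is a standard Brownian motion.
Hence the pieces are independent, and they concatenate to independent Brownian
motions.
\end{proof}

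\begin{theorem}\label{strong}
Let only the origin be initially active, and let $\eps>0$. For each $t\ge1$ there
is a coupling such that, with probability $1-O(t^{-A})$ for every $A$,
\[
|U^{(m)}_s-vs-\sigma Z_{s,m}|\le(m+1)\,t^{1/4+\eps}
\qquad\text{for all }s\le t,\ m\le t .
\]
\end{theorem}

\begin{proof}
Take $\delta<\min(\eps/3,1/100)$ and $T=\lceil t/d\rceil+1$. W.o.p.,
$\Delta_{j,0}\le T^{1/4+2\delta}$ for all $j\le t$. Let $kd\le s<(k+1)d$.
Rounding the points of a dissection shows that
\begin{equation}\label{round}
\Big|\max_{\mathcal T_{k,m}}\sum_{j=0}^m\big[S^{(j)}_{k_j}-S^{(j)}_{k_{j-1}}\big]
-\sigma Z_{s,m}\Big|\le2\sum_{j=0}^mR_{j,0}.
\end{equation}
The upper estimate now follows from $U^{(m)}_s\le\hU_{m,k}$ and Lemma
\ref{upper}. By \eqref{unit}, w.o.p.\ $U^{(m)}_s\ge U^{(m)}_{kd}-\kappa$ for all
the $s$ and $m$ considered. The lower estimate therefore follows from \eqref{UV}
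and Lemma \ref{lower}, since $\kappa^{10}\le T^{1/4}$.
\end{proof}

\subsection{From the strip to a vertex}
Let $H(n,m):=\inf\{t:U^{(m)}_t\ge n\}$. Suppose that, initially, $(n,m)$ is
inactive and no vertex to the right of column $n$ is active. By \eqref{unit},
some $(n,i)$ with $i\le m$ is active at time $H(n,m)$. Applying Lemma
\ref{onestep} at most $m$ times, we obtain
\begin{equation}\label{climb}
H(n,m)\le\tau(n,m)\le H(n,m)+\Sigma_m ,
\end{equation}
where $\Sigma_m$ is stochastically dominated by a sum of $m$ i.i.d.\ variables
whose law depends only on $q$ and has all moments finite.

\begin{proof}[Proof of Theorem \ref{main}]
Let $m=[n^a]$ and $b_n:=n^{1/2}m^{-1/6}$. For $x\in\R$, put
\[
t_n:=n/v-\sigma v^{-3/2}\sqrt n\,(2\sqrt m+xm^{-1/6}).
\]
Since $a<3/14$, we have $m\,n^{1/4+\eps}=o(b_n)$ for small $\eps$. By Theorem
\ref{strong}, $U^{(m)}_s=vs+\sigma Z_{s,m}+o(b_n)$ in probability, uniformly in
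$s\le t_n$. Also $Z_{t_n,m}\ge Z_{s,m}+B^{(m)}_{t_n}-B^{(m)}_s$. Hence the
maximum of $vs+\sigma Z_{s,m}$ over $s\le t_n$ exceeds its value at $t_n$ by at
most the supremum of a Brownian motion with drift $-v$, which is tight. Thus
\[
\max_{s\le t_n}U^{(m)}_s=vt_n+\sigma Z_{t_n,m}+o(b_n)\quad\text{in probability}.
\]
Now $\sqrt{t_n}=\sqrt{n/v}\,(1+O(\sqrt{m/n}))$ and $m=o(b_n)$. It follows from
\eqref{gue} that
\[
\P(H(n,m)\le t_n)\to1-\TW(x).
\]
By \eqref{climb}, $\tau(n,m)-H(n,m)=o(b_n)$ in probability. Since $\TW$ is
continuous, the theorem is proved.
\end{proof}

\begin{remark}
The exponent $3/14$ comes from the error $n^{1/4}$ per line in the embedding; the
pathwise bounds lose only an arbitrarily small power of $n$ per line. For fixed
$m$, the same proof shows that $(n/v-\tau(n,m))/(\sigma v^{-3/2}\sqrt n)$
converges weakly to $\lambda_{m+1}$.
\end{remark}

\section{Fixed slopes and mixing on rectangles}\label{fixed}
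The variable $Z_{t,m}$ is a supremum of centered Gaussian variables of variance
$t$. Hence $\P(|Z_{t,m}-\E Z_{t,m}|>y)\le2e^{-y^2/2t}$. Together with
\eqref{gue}, this shows that $\lambda_m/\sqrt m\to2$ in $L^1$.

\begin{lemma}\label{fast}
For every $0<\eps\le1$ there is $\theta_1>0$ with the following property. For
every $A$, uniformly in the admissible initial configuration and in the vertex
$(x,m)\ne0$ with $0\le x\le n$ and $0\le m\le\theta_1n$,
\[
\P\Big(\tau(x,m)>n/v-(2-\eps)\sigma v^{-3/2}\sqrt{nm}+n^{1/2+\delta}\Big)
=O(n^{-A}).
\]
\end{lemma}

\begin{proof}
Choose $M$ with $\E\min(\lambda_M,3\sqrt M)\ge(2-\eps/8)\sqrt M$. Constants may
now depend on $M$. For $r\ge0$, put
\[
J_r:=\min\big(V_{(r+1)M,(r+1)T}-V_{rM,rT},\ 3\sigma\sqrt{MTd}\big).
\]
Restart the process at time $rTd$, and apply Lemmas \ref{lower} and \ref{embed}
to the lines $rM+1,\dots,(r+1)M$. As in \eqref{round}, we find that, given
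$\cF_{rT}$, w.o.p.,
\begin{equation}\label{J}
J_r\ge\sigma\sqrt{Td}\,\min(\lambda',3\sqrt M)-CT^{1/4+2\delta},
\end{equation}
where $\lambda'$ has the law of $\lambda_M$.

We also need a crude bound. Let line $i$ attain $V_{rM,rT}$. Using
$V_{(r+1)M,(r+1)T}\ge V_{i,(r+1)T}$, \eqref{UV} and \eqref{unit}, we see that the
negative part of $J_r$ is at most $vTd+2\|g\|$ plus a Poisson variable of mean
$Td$. So the exceptional event in \eqref{J} is negligible for all moments. Hence
there is $T_0$ such that, for $T\ge T_0$,
\[
\E[J_r\mid\cF_{rT}]\ge(2-\eps/4)\sigma\sqrt{MTd},\qquad
\E[|J_r|^p\mid\cF_{rT}]\le C_pT^{p/2}.
\]
Summing over $r<b$, and using $V_{0,0}\ge-\|g\|$ and \eqref{UV}, we obtain
\begin{equation}\label{stair}
U^{(bM)}_{bTd}\ge vbTd+(2-\eps/4)\sigma\sqrt{bM\cdot bTd}-2\|g\|-W,
\end{equation}
where $W$ has $L^p$ norm at most $C_p\sqrt{bT}$, by Burkholder's inequality.

Put $t:=n/v-(2-\eps/2)\sigma v^{-3/2}\sqrt{nm}+\frac12n^{1/2+\delta}$. If
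$m\ge M$, take $b=[m/M]$ and $T=\lceil t/(bd)\rceil$, so that
$t\le bTd\le t+dm$. For small $\theta_1$ and large $n$ we have $T\ge T_0$ and
\[
(2-\eps/4)\sigma\sqrt{bMt}\ge(2-\eps/2)\sigma\sqrt{nm/v}-C\sqrt n .
\]
The right-hand side of \eqref{stair} is then at least
$n+\frac v2n^{1/2+\delta}-C\sqrt n-W$. Hence $H(n,m)\le t+dm$ with probability
$1-O(n^{-A})$. If $m<M$, the same conclusion follows from $U^{(m)}\ge F^{(0)}$
and Burkholder's inequality for the martingale $\Psi^{(0)}_s-vs$.

The time $\tau(x,m)$ does not depend on the initial state of $(x,m)$, nor on the
columns to its right. We may therefore take all of these inactive and use
\eqref{climb}. We have $H(x,m)\le H(n,m)$, and
$\Sigma_m\le Cm+\frac12n^{1/2+\delta}$ with probability $1-O(n^{-A})$. Finally,
$(C+d)m\le(\eps/2)\sigma v^{-3/2}\sqrt{nm}$ if $\theta_1$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slope}]
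The upper estimate for $\tau$ follows from Lemma \ref{fast} and the
Borel-Cantelli lemma.

For the lower estimate, take $T=\lceil1/\theta\rceil$ and $m=[\theta n]$. In
Lemma \ref{upper}, split the interval used on each line along the blocks. This
gives
\begin{equation}\label{animal}
\hU_{m,K}\le vKd+\sigma Z_{Kd,m}+\max_{\mathcal P}\sum_{(j,b)\in\mathcal P}\Delta_{j,b},
\end{equation}
where $\mathcal P$ ranges over the oriented lattice paths from $(0,0)$ to
$(m,[K/T])$. For $Kd\le n/v$ and large $n$, these paths have at most $C\theta n$
vertices.

By Lemma \ref{embed} and successive conditioning, the $\Delta_{j,b}$ can be
coupled below i.i.d.\ variables with tail
$\overline F(y)=\min\{1,(CT^{1/4+\delta}/y)^3\}$. By \cite{M02}, for nonnegative
i.i.d.\ weights on $\Z^2$ with tail $\overline F$, the largest weight of a
connected set of $N$ vertices containing the origin is almost surely at most
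$(C+o(1))N\int_0^\infty\overline F(y)^{1/2}dy$, where $C$ is universal. So the
last term of \eqref{animal} is eventually at most $C\theta^{3/4-\delta}n$.

By Gaussian concentration and the Borel-Cantelli lemma, almost surely
$\max_{Kd\le n/v}Z_{Kd,m}\le2n\sqrt{\theta/v}+o(n)$. Therefore, almost surely,
for all large $n$ and all $t\le n/v$,
\[
U^{(m)}_t\le vt+2\sigma n\sqrt{\theta/v}+C\theta^{3/4-\delta}n .
\]
Since $U^{(m)}\ge n$ at time $\tau(n,m)$, we conclude that
\[
\liminf_{n\to\infty}\tau(n,m)/n\ge1/v-2\sigma v^{-3/2}\sqrt\theta-C\theta^{3/4-\delta}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{cutoff}]
Let $\theta_0$ be the value of $\theta_1$ for $\eps=1$ in Lemma \ref{fast}, and
put $t_n:=n/v+s\sigma v^{-3/2}\sqrt n$. Line $0$ is a one-dimensional process, and
$\Psi^{(0)}_{kd}-\Psi^{(0)}_0-vkd=S^{(0)}_k$. Hence, by Lemma \ref{embed} and
\eqref{speed}, uniformly in the initial configuration,
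\begin{equation}\label{clt}
(F^{(0)}_t-F^{(0)}_0-vt)/(\sigma\sqrt t)\weak{t\to\infty}N(0,1).
\end{equation}

\emph{Proof of the lower estimate.}
Start from the origin alone. By \eqref{clt}, with probability $1-\Phi(s)+o(1)$,
the last $[n^{1/4}]$ vertices of line $0$ in the rectangle are inactive at time
$t_n$. The $\pi$-probability of this event tends to $0$.

\emph{Proof of the upper estimate.}
Take the configuration at time $t_n$, and replace by an independent coin the
state of each vertex $z\ne0$ which has not had a legal ring. Go through the
vertices in an order compatible with the coordinatewise partial order. Whether a
ring at $z$ is legal depends only on earlier vertices. So, given these and the
clock of $z$, the resulting state of $z$ is active with probability $q$. The
resulting configuration thus has law $\pi$. It is therefore enough to show that,
uniformly in the initial state,
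\begin{equation}\label{cover}
\P\big(\max_z\tau(z)>t_n\big)\le1-\Phi(s)+o(1),
\end{equation}
where $z\ne0$ ranges over the rectangle.

By Lemma \ref{fast}, with probability $1-o(1)$, we have $\tau(x,j)\le t_n$ for
all vertices with $j\ge n^{1/10}$. By Lemma \ref{onestep}, with probability
$1-o(1)$, we have $\tau(x,j)\le\tau(x,0)+n^{1/5}$ for all vertices with
$j<n^{1/10}$, where $\tau(0,0):=0$. This leaves line $0$, with the deadline
$t_n':=t_n-n^{1/5}$.

Put $n':=n-[n^{3/4}]$. Let $y$ be the first initially active site of line $0$ in
$(n',n]$, and $y:=n+1$ if there is none. With probability $1-o(1)$, all $x\le n'$
meet the deadline, by Lemma \ref{fast} applied with $n'$. So do all $x\in(y,n]$,
by at most $n^{3/4}$ applications of Lemma \ref{onestep}. For the remaining $x$,
the time $\tau(x,0)$ is unchanged if we make all sites of $[y,\infty)$ initially
inactive. The front then starts in $[0,n']$ and makes unit steps, so these $x$
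meet the deadline if $F^{(0)}_{t_n'}\ge n$. By \eqref{clt}, this has probability
at least $\Phi(s)-o(1)$, which proves \eqref{cover}.
\end{proof}

\appendix
\section{}
The following estimate is of the kind proved by \cite{CFM15}, and we use their
method; see also \cite{Mar19}. We include the proof because we need a bound which
is uniform in the configuration.

\begin{lemma}\label{onestep}
Let the initial configuration be admissible, let the vertex $x$ be active, and
let $y=x+(1,0)$ or $y=x+(0,1)$. Then $\P(\tau(y)>t)\le C\exp(-ct^{1/5})$.
\end{lemma}

\begin{proof}
We may assume that $t\ge1$ and that $y$ is initially inactive. Let
$\ell:=\lceil t^{1/5}\rceil$ and $Q:=x-\{0,\dots,\ell\}^2$.

Fix $s\le t$, and suppose that no vertex of $Q$ is active at time $s$. Then $x$
has had a legal ring, at which moment its left or lower neighbour was active.
That neighbour has had a legal ring as well, and so on. Thus at least $\ell+1$
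vertices of $Q$ have had a legal ring by time $s$, and all are inactive. Reveal
the vertices as in the proof of Theorem \ref{cutoff}. Each vertex found to have
had a legal ring is inactive with conditional probability $1-q$. So the event in
question has probability at most $(1-q)^{\ell+1}$. By Markov's inequality, except
with probability $2(1-q)^{\ell+1}$, the box $Q$ contains an active vertex during
at least half of $[0,t]$. Some $z\in Q$ is then active for a total time at least
$t':=t/(2(\ell+1)^2)$.

Fix $z\in Q\cap\Z_+^2$, and let $\Lambda:=\{w:z\le w\le y,\ w\ne z\}$. The
vertices $w\le y$ outside $\Lambda$ are not influenced by $\Lambda$. Condition on
their trajectories. The process in $\Lambda$ is then a time-inhomogeneous Markov
chain whose generator is, at each time, reversible for the product measure $\pi$.

When $z$ is active, the Dirichlet form of this chain dominates that of the
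one-dimensional chain along an oriented path from $z$ to $y$. By (E1), its value
at $f$ is at least $\gamma\,\pi(\operatorname{var}f)$, the variance being taken
over the vertices of the path. If $f$ vanishes when $y$ is active, this is at
least $\gamma q\,\pi(f^2)$. So, if $z$ is active for a total time at least $t'$,
the evolution killed when $y$ becomes active has norm at most $e^{-\gamma qt'}$
in $L^2(\pi)$. From any initial state, the conditional probability that
$\tau(y)>t$ is then at most
\[
\min(q,1-q)^{-|\Lambda|/2}e^{-\gamma qt'}\le\exp(Ct^{2/5}-ct^{3/5}).
\]
Summing over $z$ completes the proof.
\end{proof}

\end{document}
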